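\documentclass[letterpaper]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shC}{\mathscr{C}}
\newcommand{\shG}{\mathscr{G}}
\newcommand{\shK}{\mathscr{K}}
\newcommand{\shZ}{\mathscr{Z}}
\newcommand{\derR}{\mathbf{R}}
\newcommand{\Bsm}{B^{\mathrm{sm}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}

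\begin{document}

\title[Lagrangian Fibrations and Sawon's Conjecture]{Rational Curves in Lagrangian Fibrations and Sawon's Conjecture on the Milnor Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sawon's conjecture for compact hyper-K\"ahler manifolds with $b_2 \geq 5$: in dimension $2n$, the top Chern character is nonzero and has sign $(-1)^n$. More generally, the generalized Fujiki constant of $\ch_{2k}$ is nonzero of sign $(-1)^k$ for every $1 \leq k \leq n$. We use rational curves of minimal degree among those not contracted by a Lagrangian fibration to construct multisections along which the tangent bundle contains a big line bundle. In characteristic $p$, two such multisections force the middle cohomology of the Frobenius pullbacks of the tangent bundle to grow at the maximal rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

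The second Chern number of a K3 surface is positive, and an elliptic fibration explains why: this number counts singular fibers. In higher dimension, the role of K3 surfaces is played by \emph{hyper-K\"ahler manifolds}, that is, simply connected compact K\"ahler manifolds $X$ for which $H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. The role of elliptic fibrations is played by Lagrangian fibrations. These are now known to exist in every deformation class with $b_2 \geq 5$. Their singular fibers have not been classified, but de Cataldo, Kim and Schnell \cite{dCKS} have shown that a family of commutative groups acts on all of them.

One is led to ask what a Lagrangian fibration says about the Chern numbers of $X$. For $\dim X = 2n$, the most basic of these from the point of view of cobordism is the \emph{Milnor genus} $\int_X \ch_{2n}(T_X)$, which vanishes on all nontrivial products. A conjecture going back to Sawon's thesis \cite{Sawon}, and taken up by Oberdieck, Song and Voisin \cite[\S4]{OSV}, predicts that it is nonzero and has sign $(-1)^n$. We prove this, together with its analogue in every degree.

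\begin{introtheorem}[\textbf{The Nonvanishing Theorem}]\label{thm:A}
Let $X$ be a hyper-K\"ahler manifold of dimension $2n$ with $b_2(X) \geq 5$, and let $\omega$ be a K\"ahler class. Then
\[
(-1)^k \int_X \ch_{2k}(T_X)\, \omega^{2n-2k} > 0 \qquad \text{for } 1 \leq k \leq n.
\]
In particular, the Milnor genus of $X$ is nonzero and has sign $(-1)^n$.
\end{introtheorem}

It follows that $X$ is indecomposable in the rational complex cobordism ring. Moreover, by the criterion in \cite[\S2]{OSV}, \emph{any} sequence of hyper-K\"ahler manifolds with $b_2 \geq 5$, one in each even dimension, freely generates the $\QQ$-algebra of cobordism classes whose Chern numbers involving an odd Chern class vanish.

The main difficulty is to show that these numbers are not zero. Consider the orbifold $S^n/\mathfrak{S}_n$, where $S$ is an elliptic K3 surface. It satisfies the Fujiki relations and has a Lagrangian fibration over $\PP^n$, and yet $\ch_{2k} = 0$ for all $k \geq 2$. A proof must therefore use some geometry that this orbifold does not have. That geometry is the content of our second result.

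\begin{introtheorem}\label{thm:B}
Every hyper-K\"ahler manifold with $b_2 \geq 5$ has a projective deformation $X$ with a Lagrangian fibration $f \colon X \to \PP^n$ and two Lagrangian multisections $\mu_i \colon M_i \to X$, $i = 1,2$, with the following properties. Each $\mu_i^* T_X$ contains a big and semiample line bundle. The two multisections meet transversally at a point, and at this point the symplectic form pairs the two line bundles nontrivially.
\end{introtheorem}

Here a multisection is only required to be generically finite over the base. The precise statement is Theorem~\ref{thm:multisections}. The model is a fibration with a section, for which one uses $\shO(1) \subseteq T_{\PP^n}$. In general there need not even be local sections, and we construct $M_i$ out of rational curves.

Our third result converts such a configuration into cohomology. It has nothing to do with symplectic forms. We write $F$ for the absolute Frobenius.

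\begin{introtheorem}\label{thm:C}
Let $E$ be a vector bundle on a smooth projective variety $W$ of dimension $2k$ over an algebraically closed field of characteristic $p$. Let $Z_1, Z_2$ be smooth $k$-dimensional subvarieties that meet transversally at a point $x$. Suppose that $E|_{Z_1}$ and $E^*|_{Z_2}$ contain ample line bundles that pair nontrivially at $x$. Then
\[
\liminf_{e \to \infty}\ p^{-2ke} \dim H^k(W, F^{e*}E) > 0.
\]
\end{introtheorem}

We prove a more flexible version in Theorem~\ref{thm:growth}.

The assumption $b_2 \geq 5$ is used only to find a suitable Lagrangian fibration in the deformation class. We do not treat the cases $b_2 = 3,4$, for which no examples are known. Nor do we settle the more general question in \cite{OSV} about the signs of arbitrary products of Chern characters.

\subsection{Earlier work}

The case $k=1$ of Theorem~\ref{thm:A} is a classical consequence of Yau's theorem. Hitchin and Sawon \cite{HS} and Jiang \cite{Jiang} used Rozansky--Witten theory to prove positivity for $\td^{1/2}$ and for $\td$, respectively. Oberdieck, Song and Voisin \cite{OSV} computed the Milnor genus of Hilbert schemes of K3 surfaces and of generalized Kummer varieties, and proved the conjecture for fourfolds. The case $k=2$ is the hypothesis in the conditional bound on $b_2$ of Beckmann and Song \cite[Thm.~1.1]{BS}, who verified it for the known deformation types. For recent inequalities on sixfolds, see \cite{FWWZ}.

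Our proof depends on three recent results that are currently available as preprints: the SYZ conjecture \cite{EM,OAI-SYZ}, the fact that the base is a projective space \cite{OAI-base}, and the absence of multiple fibers in codimension one \cite{Kim,KV}. They are stated in Section~\ref{sec:background}. The idea of reading off the sign of a Chern character from Frobenius pullbacks comes from commutative algebra, in particular from the work of Dutta and Roberts \cite{Roberts}. The vanishing theorem in Section~\ref{sec:vanishing} uses Arapura's method \cite{Arapura}. It is a substitute, in characteristic $p$, for Verbitsky's vanishing theorem \cite{Verbitsky}.

\subsection{Outline of the proof}

In Chapter~\ref{ch:model}, we deform $X$ so that it has a Lagrangian fibration, together with an automorphism $g$ of infinite order that acts by translation on the smooth fibers. Using the family of groups from \cite{dCKS} to control the local monodromy, we show that the very general fiber is a simple abelian variety. This is the step that fails for $S^n/\mathfrak{S}_n$.

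In Chapter~\ref{ch:curves}, we study rational curves of minimal degree among those not contained in a fiber. Those that meet a fixed general fiber sweep out a Lagrangian subvariety. Because the fibers are simple, this subvariety dominates the base, and the tangent lines to the curves give a big line bundle on it. We take two such subvarieties and move one of them by a high power of $g$ to obtain Theorem~\ref{thm:B}.

Chapter~\ref{ch:frobenius} takes place in characteristic $p$. We prove Theorem~\ref{thm:C} by a residue computation. We also use $g$ to show that, after a negative twist, each Frobenius pullback of $T_X$ has only one nonzero higher direct image. In Chapter~\ref{ch:proof}, we compare the two results with the Riemann--Roch formula.

\section{Choosing the Lagrangian fibration}\label{ch:model}

\subsection{Results that we use}\label{sec:background}

Fix a deformation class of hyper-K\"ahler manifolds of dimension $2n$ with $b_2 \geq 5$, and let $q$ be the Beauville--Bogomolov--Fujiki form.

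\begin{enumerate}[label=(H\arabic*)]
\item\label{H:Fujiki} \emph{Fujiki relations} \cite[Thm.~2.1]{BS}. If $c \in H^{4j}(X,\QQ)$ is a polynomial in the Chern classes, there is a constant $C(c)$ such that $\int_X c\, \alpha^{2n-2j} = C(c)\, q(\alpha)^{n-j}$ for all $\alpha \in H^2(X,\RR)$.

\item\label{H:Torelli} \emph{K\"ahler cones and the Torelli theorem.} The hyperplanes orthogonal to the MBM classes of type $(1,1)$ cut the positive cone into chambers. The K\"ahler cone is one of the chambers, and each of its walls is orthogonal to a rational curve \cite{AV-curves}. There is a constant $N_0$ such that $-N_0 \leq q(z) < 0$ for every primitive MBM class $z$ \cite{AV-bound}. The period map is surjective, and every chamber is the K\"ahler cone of a marked deformation with the given period. A monodromy operator that preserves the Hodge structure and the K\"ahler cone is induced by an automorphism \cite{Markman}. The monodromy group has finite index in the orthogonal group \cite[Thm.~8.2]{BL}.

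\item\label{H:SYZ} \emph{Lagrangian fibrations.} A nontrivial nef line bundle with $q = 0$ is semiample and defines a Lagrangian fibration $f \colon X \to B$ \cite{EM,OAI-SYZ}. If $X$ is projective, then $B \cong \PP^n$ \cite{OAI-base}; see also \cite{Liu}. There are no multiple fibers in codimension one \cite{Kim,KV}. The morphism $f$ is equidimensional, hence flat, and $\sigma$ pulls back to zero on every smooth projective variety that maps into a fiber \cite{Matsushita}.

\item\label{H:group} \emph{The family of groups} \cite[Thm.~A, \S\S2, 6.1, 6.3]{dCKS}. A covector $\eta \in T_b^*B$ determines a vector field $\xi_\eta$ on the fiber $X_b$, by the rule $\sigma(\xi_\eta, -) = f^*\eta$. The flows define an action of $T^*B$. It factors through a family $G \to B$ of $n$-dimensional commutative meromorphic groups, which act faithfully and meromorphically on the fibers. Each $G_b^\circ$ is an extension of a compact complex torus by a linear algebraic group. The set of points where the torus has dimension $\leq r$ is itself of dimension $\leq r$. The group $H_1(G_b^\circ,\ZZ)$ is the group of local monodromy invariants at $b$ in the first homology of a nearby smooth fiber.

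\item\label{H:Betti} \emph{Parabolic automorphisms.} Let $g$ be an automorphism of a projective $X$ that preserves the fibration and acts on $H^2(X)$ by a nontrivial unipotent operator. Then some power of $g$ acts trivially on $B$, and by translation on the smooth fibers \cite{AV-parabolic}. Locally over the set $\Bsm$ of regular values, $G$ is the quotient of $T^*B$ by the lattice spanned by holomorphic $1$-forms $\gamma_1, \dotsc, \gamma_{2n}$. The translation is given by a holomorphic $1$-form $\sum x_j \gamma_j$ with real-valued coefficients $x_j$. The \emph{Betti map} $(x_1, \dotsc, x_{2n})$ has rank $2n$ on a dense open set \cite{AC}.
\end{enumerate}

\subsection{Constructing the deformation}

The following construction is a variant of the one in \cite[\S2.2]{AV-parabolic}. We do not distinguish between a line bundle on $X$ and its first Chern class.

\begin{proposition}\label{prop:model}
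The deformation class contains a projective manifold $X$ with a Lagrangian fibration $f \colon X \to B = \PP^n$ such that, with $L = f^*\shO(1)$:
\begin{enumerate}[label=(\alph*)]
\item $\Pic(X)$ has rank $3$, and no MBM class of type $(1,1)$ is orthogonal to $L$.
\item The pullback of every prime divisor in $B$ is reduced and irreducible.
\item There is an automorphism $g$ over $B$ that acts by translation on the smooth fibers, with Betti map generically of rank $2n$. For every ample line bundle $H$, one has $(g^*-1)^2 H = aL$ with a positive integer $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Meyer's theorem, the lattice $H^2(X,\ZZ)$ contains a primitive isotropic vector $\ell$. The lattice $\ell^\perp/\ZZ\ell$ has signature $(2, b_2-4)$, so we can choose $v \in \ell^\perp$, primitive modulo $\ell$, with $q(v) < -N_0$. Let $S$ be a primitive sublattice of rank $3$ that contains $\ell$, $v$, and a vector not orthogonal to $\ell$. It has signature $(1,2)$, and
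\[
S \cap \ell^\perp = \ZZ\ell + \ZZ v.
\]
Every vector of negative square in $S \cap \ell^\perp$ has square less than $-N_0$, and so is not an MBM class. Take $X$ with $\Pic(X) = S$. It is projective by Huybrechts' criterion. We choose the sign of $\ell$ so that $\ell$ lies in the closure of the positive cone.

Consider the convex set
\[
\mathcal{H} = \{\, \omega \in H^{1,1}(X,\RR) \mid q(\omega,\ell) = 1,\ q(\omega) > N_0 \,\}.
\]
Let $z \in S$ be a primitive MBM class, with its sign chosen so that $c = q(z,\ell) \geq 1$. Since $z - c\omega$ is orthogonal to $\ell$, it has nonpositive square, and so
\[
2c\, q(z,\omega) \geq q(z) + c^2 q(\omega) > 0 \qquad \text{for } \omega \in \mathcal{H}.
\]
Thus $\mathcal{H}$ lies in a single chamber, and by \ref{H:Torelli} we may assume that this is the K\"ahler cone. As $\mathcal{H}$ is stable under adding $\ell$, the class $\ell$ is nef. Now \ref{H:SYZ} gives $f$, with $L$ a positive multiple of $\ell$. This proves (a).

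Let $E$ be an irreducible component of the preimage of a prime divisor $D \subseteq B$. It does not meet a general fiber, so $q(E,\ell) = 0$ by \ref{H:Fujiki}. A prime divisor of negative square is proportional to an MBM class, and therefore $E \in \ZZ\ell$. It follows that $E$ has degree zero on every curve in a fiber. Because the fibers are connected, $E$ contains every fiber that it meets. So $E = f^{-1}(D)$ as a set, and $f^*D = E$ by \ref{H:SYZ}. This proves (b).

For a sufficiently divisible multiple $w$ of $v$, the Eichler transvection
\begin{equation}\label{eq:Eichler}
t(\alpha) = \alpha + q(\alpha,\ell) w - q(\alpha,w)\ell - \tfrac12 q(w) q(\alpha,\ell)\ell
\end{equation}
is a monodromy operator. It is the identity on $S^\perp$ and preserves $\mathcal{H}$, so $t = g^*$ for an automorphism $g$. We have $(t-1)^2 \alpha = -q(w) q(\alpha,\ell)\ell$. After replacing $g$ by a power, (c) follows from \ref{H:Betti}.
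\end{proof}

From now on, we fix $X$, $f$ and $g$ as in the proposition, as well as an ample line bundle $H$.

\subsection{Local monodromy}

Let $V$ be the variation of Hodge structure $R^1 f_* \QQ$ on $\Bsm$, and let $\Gamma$ be its monodromy group. Because $\PP^n$ is simply connected, $\Gamma$ is generated by \emph{meridians}, meaning local monodromy transformations at general points of the discriminant divisor. The next lemma is well known.

\begin{lemma}\label{lem:invariants}
For $b \in \Bsm$, the kernel of $H^2(X,\QQ) \to H^2(X_b,\QQ)$ is $L^\perp$. We have $V^\Gamma = 0$ and $\dim (\bigwedge^2 V)^\Gamma = 1$, and $V$ is irreducible as a variation of Hodge structure.
\end{lemma}

\begin{proof}
The restriction of any $\alpha \in H^2(X,\QQ)$ to $X_b$ has type $(1,1)$, because $X_b$ is Lagrangian. By \ref{H:Fujiki}, the integral of $(H + t\alpha)^n$ over $X_b$ is a fixed positive multiple of $q(H + t\alpha, L)^n$. The first assertion now follows from the Hodge--Riemann relations on $X_b$. The global invariant cycle theorem gives the two statements about invariants. A nontrivial subvariation would split the polarization into two independent invariant classes.
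\end{proof}

\begin{lemma}\label{lem:meridian}
Every meridian $\tau$ satisfies $\rk(\tau - 1) \leq 2$, and no meridian has order $2$.
\end{lemma}

\begin{proof}
Let $b$ be a general point of a component of the discriminant divisor. By \ref{H:group}, the compact quotient of $G_b^\circ$ has dimension at least $n-1$. So $H_1(G_b^\circ,\ZZ)$, which is the group of invariants of $\tau$, has rank at least $2n-2$.

Suppose that $\tau$ has order $2$. Restrict $f$ to the completion $\operatorname{Spec} \CC[[t]]$ of a general line at its point $b$. The result is a regular projective scheme $\mathcal{X}$ with trivial canonical bundle. Its special fiber is reduced by Proposition~\ref{prop:model}(b). So there is a section, and the generic fiber is an abelian variety.

After the base change $t = u^2$, this abelian variety extends to an abelian scheme $\mathcal{A}$, and $\mathcal{X}$ is birational to $\mathcal{A}/\iota$, where $\iota$ is the Galois involution. On the first cohomology of the special fiber, $\iota$ acts as $\tau$. Since $\rk(\tau-1) \leq 2$, it has exactly one eigenvalue $-1$ on the Lie algebra. Its eigenvalues at each fixed point of $\mathcal{A}$ are therefore $(-1,-1,1,\dotsc,1)$, and it preserves a generator of the canonical bundle.

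Blowing up the singular locus of $\mathcal{A}/\iota$ gives a second regular projective model $\mathcal{X}'$ with trivial canonical bundle. The special fiber of $\mathcal{X}'$ has a component of multiplicity $2$, because $t = u^2$ and $\mathcal{A} \to \mathcal{A}/\iota$ is \'etale in codimension one. But $\mathcal{X}$ and $\mathcal{X}'$ are birational minimal models, hence isomorphic in codimension one. This is a contradiction.
\end{proof}

\subsection{Simplicity of the fibers}

Results of the following kind for very general fibrations are due to van Geemen and Voisin \cite{vGV}; see also \cite{Varvak}. Our $X$ is not very general and $b_2$ may be small, so we give a direct argument.

\begin{proposition}\label{prop:simple}
The very general fiber of $f$ is a simple abelian variety.
\end{proposition}

\begin{proof}
We first show that the period map of $V$ is not constant. If it were, $\Gamma$ would be finite and would preserve $V^{1,0}$ and its dual $V^{0,1}$. By Lemma~\ref{lem:invariants}, the representation $V^{1,0}$ is then irreducible and nontrivial. By Lemma~\ref{lem:meridian}, a nontrivial meridian acts on it as a complex reflection of order at least $3$. Its determinant is not real, and so $V^{1,0} \not\cong V^{0,1}$. It follows that $K = \End_\Gamma(V)$ is an imaginary quadratic field that consists of Hodge endomorphisms.

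Let $X_{\mathrm{gen}}$ be the generic fiber and $J$ its Picard variety. Then $J(\CC(B)) \otimes \QQ$ is a vector space over $K$. On the other hand, $\Pic(X_{\mathrm{gen}}) = \Pic(X)/\ZZ L$ by Proposition~\ref{prop:model}(b), and so
\[
J(\CC(B)) \otimes \QQ \cong \bigl( \Pic(X)_\QQ \cap L^\perp \bigr) / \QQ L
\]
has dimension $1$ over $\QQ$. This is impossible.

Next, consider the isotypic components of the Hodge structure $V_b$ at a very general point. The group $\Gamma$ permutes them, transitively by Lemma~\ref{lem:invariants}. If there is more than one, then some meridian $\tau$ cyclically permutes $r \geq 2$ components, each of dimension $2d$. On their direct sum, $\tau - 1$ has rank at least $2d(r-1)$, with equality only if $\tau^r$ is the identity there. Since $\rk(\tau-1) \leq 2$, we get $d=1$ and $r=2$, and $\tau$ is the identity on all the other components. Then $\tau$ has order $2$, contrary to Lemma~\ref{lem:meridian}.

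So over a small ball in $\Bsm$, we have $V \cong V_1^{\oplus m}$, with $V_1$ simple at a very general point. Suppose that $m \geq 2$, and choose a nontrivial decomposition $V = V' \oplus V''$ that is orthogonal for the polarization $Q$. According to Donagi and Markman \cite{DM}, $\sigma$ and $Q$ identify $T_B$ with $V^{1,0}$ in such a way that
\[
c(u,v,w) = Q(\nabla_u v, w)
\]
is a symmetric cubic form. Let $T_B = T' \oplus T''$ be the induced decomposition. We have $c(T_B, T', T'') = 0$, and by symmetry
\[
c(T'',T',T') = c(T',T'',T'') = 0.
\]
Thus $V'$ is constant in the directions $T''$, and $V''$ is constant in the directions $T'$. Both are sums of copies of $V_1$, so $V_1$ is constant. We excluded this above, and so $m=1$.
\end{proof}

\section{Horizontal rational curves}\label{ch:curves}

We call a curve $C \subseteq X$ \emph{horizontal} if $L \cdot C > 0$. In this chapter, we use horizontal rational curves to prove Theorem~\ref{thm:B}.

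\subsection{The minimal family}

\begin{lemma}
There is a horizontal rational curve in $X$.
\end{lemma}

\begin{proof}
If the K\"ahler cone is smaller than the positive cone, then by \ref{H:Torelli} there is a rational curve whose class is proportional to an MBM class. It is horizontal by Proposition~\ref{prop:model}(a).

Suppose now that the two cones are equal. As $V^\Gamma = 0$, some meridian is nontrivial. At a general point $b$ of the corresponding divisor, $G_b^\circ$ is not compact by \ref{H:group}, and so it contains $\mathbb{G}_a$ or $\mathbb{G}_m$. This subgroup acts faithfully and meromorphically on the reduced fiber $X_b$. The closure of a nontrivial orbit is a rational curve $C$.

Choose an isotropic class $\ell' \in \Pic(X)$ with $q(\ell', L) \neq 0$, and a class $w' \in \Pic(X)$ of negative square orthogonal to $\ell'$. If $w'$ is sufficiently divisible, the transvection \eqref{eq:Eichler} formed with $\ell'$ and $w'$ is induced by an automorphism $g'$. The classes $(g'^*)^j L$ span $\Pic(X)_\QQ$, so they cannot all have degree zero on $C$. One of the curves $g'^j(C)$ is therefore horizontal.
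\end{proof}

Choose a horizontal rational curve of minimal $H$-degree. By a theorem of Ran \cite{Ran} (see also \cite[\S4]{AV-curves}), it belongs to an irreducible component $R$ of the normalized space of rational curves with $\dim R \geq 2n-2$.

The variety $R$ is projective. Indeed, a limit cycle has rational components, and at least one of them is horizontal. By minimality, that component is the whole cycle. The universal curve $U \to R$ is a $\PP^1$-bundle \cite[II.2]{Kollar}, and we write
\[
\mu \colon U \to X, \qquad \nu = f \circ \mu \colon U \to B.
\]

Let $b \in \nu(U)$, and let $D$ be an irreducible component of $\nu^{-1}(b)$. The morphism $D \to R$ is finite, because the curves are horizontal. Choose a resolution $\tilde{D} \to D$ that is an isomorphism over the smooth locus, and set
\begin{equation}\label{eq:M}
M = \tilde{D} \times_R U.
\end{equation}
This is a $\PP^1$-bundle over $\tilde{D}$, with a tautological section $\Sigma$ that maps into $X_b$. We keep the letters $\mu$ and $\nu$ for the morphisms from $M$ to $X$ and to $B$.

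The line bundle $A = T_{M/\tilde{D}}(-\Sigma)$ has degree $1$ on the rulings and is trivial on $\Sigma$. The line bundle $\mu^*L$ has some degree $d > 0$ on the rulings and is also trivial on $\Sigma$. So we obtain an isomorphism and a morphism
\begin{equation}\label{eq:A}
A^d \cong \mu^* L, \qquad \zeta \colon A \to T_{M/\tilde{D}} \xrightarrow{d\mu} \mu^* T_X.
\end{equation}

\subsection{The curves that meet a fiber}

\begin{lemma}\label{lem:Lagrangian}
The morphism $\nu \colon U \to B$ is surjective, and $\dim R = 2n-2$. For every $M$ as in \eqref{eq:M}, the morphism $\mu \colon M \to X$ is generically finite onto a Lagrangian subvariety.
\end{lemma}

\begin{proof}
Suppose that $\mu \colon M \to X$ is not generically finite. Then a curve through a general point of $M$ is contracted to a point outside $X_b$. Pulling back the family of rational curves to the normalization of this curve, we get a ruled surface whose image in $X$ is a surface. It has two disjoint sections: $\Sigma_0$ maps into $X_b$, and $\Sigma_1$ maps to a point. The class $L$ has degree zero on both and positive degree on the rulings. So $\Sigma_0$ and $\Sigma_1$ are numerically equivalent, and $\Sigma_1^2 = 0$. But $H$ pulls back to a nef and big class orthogonal to $\Sigma_1$, and the Hodge index theorem gives $\Sigma_1^2 < 0$. This proves generic finiteness.

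Every holomorphic $2$-form on $M$ comes from $\tilde{D}$. The form $\mu^*\sigma$ vanishes on $\Sigma$ by \ref{H:SYZ}, and therefore vanishes on $M$. So $\mu(M)$ is isotropic, and
\[
n \geq \dim M = \dim D + 1 \geq \dim R + 2 - \dim \nu(U) \geq 2n - \dim \nu(U) \geq n.
\]
Equality must hold throughout.
\end{proof}

\begin{lemma}\label{lem:dominant}
The morphism $\nu \times \nu \colon U \times_R U \to B \times B$ is surjective and generically finite.
\end{lemma}

\begin{proof}
Both varieties have dimension $2n$. It is enough to show that $Z = \nu(M)$ is all of $B$ when $b$ is very general. The non-simple smooth fibers lie over a countable union of closed subsets of $\Bsm$ that do not contain $b$. As $b \in Z$, the fiber over a very general point $z \in Z$ is simple.

If $\eta \in T_z^*B$ is conormal to $Z$, then $\xi_\eta$ is $\sigma$-orthogonal to $\mu(M)$. Since $\mu(M)$ is Lagrangian, $\xi_\eta$ is tangent to it. The variety $\mu(M) \cap X_z$ has dimension $n - \dim Z$, and is thus invariant under a group of translations of the same dimension. Its stabilizer is therefore an algebraic subgroup of dimension $n - \dim Z$. Because $\dim Z > 0$ and $X_z$ is simple, we get $Z = B$.
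\end{proof}

\subsection{Tangent directions}

For $u \in U$, let $v(u) \in T_{\nu(u)} B$ denote the image of a nonzero tangent vector to the ruling at $u$. It is well defined up to a scalar.

\begin{lemma}\label{lem:span}
Let $U^\circ \subseteq U$ be a dense Zariski-open subset. For very general $b \in B$, the vectors $v(u)$ with $u \in U^\circ \cap \nu^{-1}(b)$ span $T_b B$.
\end{lemma}

\begin{proof}
Let $X' = \mu(U)$, of dimension $w \leq 2n-1$. We first show, along the lines of \cite[\S4]{AV-curves}, that the tangent vectors to our curves at a general point $x \in X'$ span the $\sigma$-orthogonal complement $(T_x X')^\perp$.

A general member of $R$ lifts to a free rational curve $h \colon \PP^1 \to \tilde{X}'$ on a resolution of $X'$. Write $h^* T_{\tilde{X}'} = \bigoplus_{i=1}^w \shO(a_i)$ with $a_i \geq 0$, and let $j$ be the number of positive $a_i$. All small deformations of $h$ give members of $R$, and so
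\[
2n-2 = \dim R = w + \sum a_i - 3.
\]
Since $R$ is proper, only finitely many of its members pass through two distinct points of $X$, by bend and break. Hence $h^* T_{\tilde{X}'}(-2)$ has at most one independent section (compare \cite[IV.2.9]{Kollar}). This gives $\sum a_i \leq j+1$, and therefore $j \geq 2n-w$.

Now deform $h$, keeping $x = h(0)$ fixed. The map that sends a deformation to its tangent vector at $0$ has a differential of rank $j$. So these tangent vectors span a space of dimension at least $j$. They all lie in $(T_x X')^\perp$, because $\sigma(dh,-)$ is a section of $h^*\Omega^1_{\tilde{X}'} \otimes \omega_{\PP^1}$, which has no nonzero sections. As $\dim (T_x X')^\perp = 2n-w$, the claim follows. Note that we only used curves close to a given general one.

Suppose that a nonzero $\eta \in T_b^*B$ annihilates all the vectors $v(u)$ in the statement. By the claim, $\xi_\eta(x) \in T_x X'$ at the general points $x$ of $X' \cap X_b$. So $X' \cap X_b$ has a positive-dimensional stabilizer. It is nonempty by Lemma~\ref{lem:Lagrangian}, and it is not all of $X_b$ because $X' \neq X$. This contradicts Proposition~\ref{prop:simple}.
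\end{proof}

\subsection{Proof of Theorem~\ref*{thm:B}}

\begin{theorem}\label{thm:multisections}
For $i=1,2$, there exist a smooth projective $n$-fold $M_i$, a morphism $\mu_i \colon M_i \to X$ with Lagrangian image, a line bundle $A_i$ with a morphism $\zeta_i \colon A_i \to \mu_i^* T_X$, and a point $m_i \in M_i$, such that:
\begin{enumerate}[label=(\alph*)]
\item A positive power of $A_i$ is isomorphic to $\mu_i^* L$.
\item The points $m_1$ and $m_2$ have the same image $x \in X$, and $b = f(x)$ lies in $\Bsm$. Both $M_i$ and $\mu_i(M_i)$ are finite \'etale over a neighborhood of $b$.
\item The two images meet transversally at $x$, and $\sigma\bigl( \zeta_1(m_1), \zeta_2(m_2) \bigr) \neq 0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dominant}, there is a dense Zariski-open subset $U^\circ \subseteq U$ with the following property: for each $u \in U^\circ$, there is a point $u' \neq u$ on the same ruling such that $\nu \times \nu$ is \'etale at $(u',u)$. Form $M$ as in \eqref{eq:M}, using the component $D$ of $\nu^{-1}(\nu(u'))$ that contains $u'$. Then $M \to B$ is \'etale at the point $(u',u)$, and there $df \circ \zeta$ spans the line $\CC\, v(u)$.

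On a small ball in $\Bsm$, write $g$ as translation by $\alpha = \sum x_j \gamma_j$, as in \ref{H:Betti}. For a point $b$ of the ball, define
\[
S_b = \sum_j dx_j \otimes \gamma_j(b) \colon T_b B \to T_b^* B.
\]
This is the derivative at $b$ of the holomorphic $1$-form $\alpha - \sum x_j(b)\gamma_j$, which vanishes at $b$, and so it is complex linear. It is invertible wherever the Betti map has rank $2n$. By Lemma~\ref{lem:span}, we can find such a point $b_*$, and two points $u_1, u_2 \in U^\circ$ over $b_*$, with
\[
\langle S_{b_*} v(u_2), v(u_1) \rangle \neq 0.
\]

Let $M_i$, $A_i$, $\zeta_i$ be the data attached to $u_i$; then (a) holds by \eqref{eq:A}. Near $b_*$, the chosen sheet of $M_i$ defines a holomorphic section $s_i$ of $f$. On this sheet, $\zeta_i$ spans the line generated by $ds_i(v_i)$, for a vector field $v_i$ on the base. After moving $b_*$ slightly, we may assume that $M_i$ and its image in $X$ are finite \'etale near $b_*$. We still have that $S_{b_*}$ is invertible and $\langle S_{b_*} v_2, v_1 \rangle \neq 0$.

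Write $s_2 = s_1 + \sum y_j \gamma_j$, with real-valued functions $y_j$. Then
\[
g^N s_2 = s_1 + \sum_j (y_j + N x_j)\gamma_j.
\]
The maps $(x_j + y_j/N)_j$ converge in the $C^1$-topology to the Betti map, which is a local diffeomorphism at $b_*$. So for $N \gg 0$, there are points $b_N$ converging to $b_*$ at which all the numbers $y_j + Nx_j$ are integers. The sections $g^N s_2$ and $s_1$ agree at $b_N$, and there
\[
d(g^N s_2)(v) = ds_1(v) + \xi_{S_N v}, \qquad \text{where } S_N/N \to S_{b_*}.
\]
For large $N$, the map $S_N$ is invertible, so the two sections are transversal. Since $s_1$ is Lagrangian, we also have
\[
\sigma\bigl( d(g^N s_2)(v_2),\, ds_1(v_1) \bigr) = \langle S_N v_2, v_1 \rangle \neq 0.
\]
It remains to replace $\mu_2$ by $g^N \circ \mu_2$, to replace $\zeta_2$ by $dg^N \circ \zeta_2$, and to take $b = b_N$.
\end{proof}

\section{Cohomology of Frobenius pullbacks}\label{ch:frobenius}

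In this chapter, we work over an algebraically closed field $\Bbbk$ of characteristic $p > 0$.

\subsection{Proof of Theorem~\ref*{thm:C}}

Let us say that a line bundle $A$ on a projective variety is \emph{ample at a point $m$} if, for every coherent sheaf $\shG$, the sheaf $\shG \otimes A^j$ is generated at $m$ by global sections for all $j \gg 0$.

\begin{theorem}\label{thm:growth}
Let $W$ be a projective Gorenstein scheme of pure dimension $2k$, let $x \in W$ be a smooth point, and let $E$ be a vector bundle on $W$. For $i = 1,2$, let $\mu_i \colon M_i \to W$ be a morphism from an integral projective variety of dimension $k$, and let $m_i \in \mu_i^{-1}(x)$. Assume the following:
\begin{enumerate}[label=(\alph*)]
\item The images $Z_i = \mu_i(M_i)$ are smooth and transversal at $x$, and $\mu_i$ is finite \'etale over a neighborhood of $x$ in $Z_i$.
\item There are line bundles $A_i$, ample at $m_i$, and morphisms $\zeta_1 \colon A_1 \to \mu_1^* E$ and $\zeta_2 \colon A_2 \to \mu_2^* E^*$ with $\langle \zeta_1(m_1), \zeta_2(m_2) \rangle \neq 0$.
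\end{enumerate}
Then for every line bundle $N$ on $W$,
\[
\liminf_{e \to \infty}\ p^{-2ke} \dim H^k(W, F^{e*}E \otimes N) > 0.
\]
\end{theorem}

\begin{proof}
The plan is to construct two cohomology classes, supported on $Z_1$ and $Z_2$, whose product is supported at $x$.

Set $\shG_i = \mu_{i*}\omega_{M_i} \otimes \omega_W^{-1}$, where $\omega$ denotes the dualizing sheaf. The trace map of Grothendieck duality gives a morphism $t_i \colon \shG_i \to \shO_W[k]$ in the derived category. Consider the product
\[
t = t_1 \otimes t_2 \colon \shG_1 \otimes^{\mathbf{L}} \shG_2 \to \shO_W[2k].
\]
Because $x$ is isolated in $Z_1 \cap Z_2$, the source is a direct sum $\shC_x \oplus \shC'$, where $\shC_x$ is supported at $x$, and $\shC'$ on the closed set $(Z_1 \cap Z_2) \setminus \{x\}$. The restriction of $t$ to $\shC'$ factors through the bounded complex $\tau_{\geq -2k}\shC'$. This complex is annihilated by a power of any section that vanishes on its support. So there are a line bundle $P_0$ and a section $s \in H^0(W,P_0)$ such that
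\begin{equation}\label{eq:kill}
s(x) \neq 0 \qquad \text{and} \qquad s \cdot t|_{\shC'} = 0.
\end{equation}

Choose local coordinates $z_1, \dotsc, z_{2k}$ at $x$ such that the first $k$ define $Z_1$ and the last $k$ define $Z_2$. Near $x$, the morphism $t_i$ is the trace of the \'etale covering $M_i \to Z_i$, followed by the fundamental class of $Z_i$. So on local sections of $\shG_1$ and $\shG_2$, the product $t$ is the product of the values of their traces at $x$, multiplied by the socle element
\[
\left[ \frac{1}{z_1 \dotsm z_{2k}} \right] \in H_x^{2k}(\shO_W).
\]

Let $P$ be the $(2k+1)$-st power of a very ample line bundle. Since $A_i$ is ample at $m_i$, there are an integer $a$ and sections
\begin{align*}
\theta_1 &\in H^0\bigl( M_1,\ \omega_{M_1} \otimes A_1^{p^a} \otimes \mu_1^*(\omega_W \otimes P \otimes P_0)^{-1} \bigr), \\
\theta_2 &\in H^0\bigl( M_2,\ \omega_{M_2} \otimes A_2^{p^a} \otimes \mu_2^*(\omega_W \otimes P)^{-1} \bigr),
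\end{align*}
such that $\theta_i$ is nonzero at $m_i$ and vanishes at the other points of $\mu_i^{-1}(x)$. To $\theta_i$ we apply $F^{a*}\zeta_i$ and then $t_i$; for $i=1$ we also multiply by $s$. This gives classes
\[
\phi_1 \in H^k(W, F^{a*}E \otimes P^{-1}), \qquad \phi_2 \in H^k(W, F^{a*}E^* \otimes P^{-1}).
\]
Let $\phi_1 \cup \phi_2 \in H^{2k}(W,P^{-2})$ be their contracted cup product. By \eqref{eq:kill}, the local description of $t$, and assumption (b), it is the image of $[c/(z_1 \dotsm z_{2k})] \in H_x^{2k}(P^{-2})$ with $c \neq 0$. Here we trivialize all line bundles near $x$.

Now pull back by $F^e$. Frobenius is compatible with cup products and with supports, so $F^{e*}\phi_1 \cup F^{e*}\phi_2$ is the image of $[c^{p^e}/(z_1 \dotsm z_{2k})^{p^e}]$. For
\[
u_1 \in H^0(W, P^{p^e} \otimes N), \qquad u_2 \in H^0(W, P^{p^e} \otimes N^{-1} \otimes \omega_W),
\]
the Serre duality pairing of $u_1 F^{e*}\phi_1$ with $u_2 F^{e*}\phi_2$ is therefore
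\begin{equation}\label{eq:residue}
c^{p^e} \operatorname{Res}_x \frac{u_1 u_2}{(z_1 \dotsm z_{2k})^{p^e}}.
\end{equation}
This residue is a perfect pairing on the algebra $\shO_{W,x}/(z_1^{p^e}, \dotsc, z_{2k}^{p^e})$, which has dimension $p^{2ke}$. The algebra is a quotient of $\shO_{W,x}/\mathfrak{m}_x^{2kp^e}$. By our choice of $P$, both spaces of sections map onto it when $e$ is large. So the pairing \eqref{eq:residue} has rank $p^{2ke}$. Since it factors through the map $u_1 \mapsto u_1 F^{e*}\phi_1$, we conclude that
\[
\dim H^k(W, F^{(a+e)*}E \otimes N) \geq p^{2ke} \qquad \text{for } e \gg 0. \qedhere
\]
\end{proof}

\subsection{A vanishing theorem}\label{sec:vanishing}

Assume now that $p$ is odd. In this section, $X$ is a smooth projective variety over $\Bbbk$ of dimension $2n$ with $\omega_X \cong \shO_X$, and $f \colon X \to B = \PP^n$ is a flat morphism. Let $L = f^*\shO(1)$, and let $H$ be ample. We assume that $g$ is an automorphism over $B$ with $(g^*-1)^2 H = aL$ in $\Pic(X)$, where $a > 0$.

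The first lemma is proved by Arapura's method \cite{Arapura}; see also \cite{Totaro}.

\begin{lemma}\label{lem:amplitude}
For every vector bundle $E$ there is an integer $m_0 > 0$, and for every vector bundle $\shG$ there is an integer $e_0$, such that
\[
H^i\bigl( X, \shG \otimes F^{e*}(E \otimes L^m) \bigr) = 0 \qquad \text{for } i > n,\ m \geq m_0,\ e \geq e_0.
\]
\end{lemma}

\begin{proof}
On $X \times X$, choose an exact sequence
\[
0 \to \shZ \to \shC_{4n} \to \dotsb \to \shC_0 \to \shO_\Delta \to 0
\]
in which $\shC_j$ is a direct sum of copies of $H^{-a_j} \boxtimes H^{-a_j}$. Tensor it by $H^{-c} \boxtimes H^c$, where $c > \max a_j$; this does not change $\shO_\Delta$. Now apply the functor $\derR p_{2*}(p_1^*(E \otimes L^m) \otimes -)$. We find that $E \otimes L^m$ is an iterated extension of copies of the complexes
\[
\derR\Gamma(X, E \otimes L^m \otimes H^{-a_j-c}) \otimes H^{c-a_j}[j], \qquad 0 \leq j \leq 4n,
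\]
and of one more complex that lives in degrees less than $-2n$.

The fibers of $f$ have dimension $n$. By Serre vanishing on $B$, the complexes $\derR\Gamma$ above therefore live in degrees $\leq n$ once $m \geq m_0$. Apply the exact functor $\shG \otimes F^{e*}(-)$ and take cohomology. For $e \geq e_0$, the bundles $\shG \otimes H^{p^e(c-a_j)}$ have no higher cohomology, so these terms contribute only in degrees $\leq n$. The last complex contributes only in negative degrees.
\end{proof}

\begin{proposition}\label{prop:vanishing}
For $e \geq 0$ and $r \geq 1$, we have
\[
\derR f_*(F^{e*}T_X \otimes H^{-r}) \cong \shK_{e,r}[-n]
\]
for a coherent sheaf $\shK_{e,r}$ on $B$. Moreover, there is an integer $m_0 > 0$ such that, for each $r$ and all sufficiently large $e$, the sheaf $\shK_{e,r}$ is $(m_0 p^e)$-regular in the sense of Castelnuovo and Mumford.
\end{proposition}

\begin{proof}
Let $P = g^*H \otimes H^{-1}$. For $N = p^j$, the assumption on $g$ gives
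\[
g^{N*} H^r \cong H^r \otimes P^{rN} \otimes L^{arN(N-1)/2} \cong H^r \otimes F^{j*}\bigl( P^r \otimes L^{ar(N-1)/2} \bigr).
\]
The bundle $E = F^{e*}\Omega_X^1 \otimes L^{-m}$ satisfies $g^*E \cong E$ for every $m \in \ZZ$. Pulling back by $g^N$, we get
\[
H^i(X, E \otimes H^r) \cong H^i\Bigl( X,\ E \otimes H^r \otimes F^{j*}\bigl( P^r \otimes L^{ar(N-1)/2} \bigr) \Bigr).
\]
For $i > n$ and $j \gg 0$, the right-hand side vanishes by Lemma~\ref{lem:amplitude}. So the left-hand side vanishes, and Serre duality gives
\[
H^i(X, F^{e*}T_X \otimes H^{-r} \otimes L^m) = 0 \qquad \text{for } i < n \text{ and all } m \in \ZZ.
\]
Taking $m \gg 0$, we see that $R^i f_*(F^{e*}T_X \otimes H^{-r}) = 0$ for $i < n$. This proves the first assertion. We now have
\[
H^i\bigl( B, \shK_{e,r}(m_0 p^e - i) \bigr) \cong H^{n+i}\bigl( X,\ H^{-r} \otimes L^{-i} \otimes F^{e*}(T_X \otimes L^{m_0}) \bigr),
\]
and so the second assertion also follows from Lemma~\ref{lem:amplitude}.
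\end{proof}

\begin{remark}
By Grothendieck duality, $R^j f_*(F^{e*}\Omega_X^1 \otimes H^r) \cong \mathscr{E}xt^j(\shK_{e,r}, \omega_B)$ is supported in codimension at least $j$. One can view this as a counterpart, for coherent sheaves, of the $\delta$-regularity inequality behind the support theorem in \cite{dCKS}.
\end{remark}

\section{Proof of the Nonvanishing Theorem}\label{ch:proof}

Fix $1 \leq k \leq n$. By \ref{H:Fujiki}, we have to prove that $(-1)^k C(\ch_{2k}) > 0$. This is invariant under deformation, so we may take $X$ as in Proposition~\ref{prop:model}.

We have $q(sH + tL) = s\bigl( s\,q(H) + 2t\,q(H,L) \bigr)$, with $q(H,L) > 0$. Comparing coefficients in \ref{H:Fujiki}, we find that for every polynomial $c$ in the Chern classes,
\begin{equation}\label{eq:Fujiki}
\int_X c\, H^\alpha L^\beta = 0 \qquad \text{if } \beta > \alpha.
\end{equation}
We also find that $(-1)^k C(\ch_{2k})$ is a positive multiple of
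\[
\kappa = (-1)^k \int_X \ch_{2k}(T_X)\, H^{n-k} L^{n-k}.
\]
Our goal is to show that $\kappa > 0$.

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}

The objects $X$, $\sigma$, $f$, $g$, $H$, and those in Theorem~\ref{thm:multisections}, are defined over a finitely generated $\ZZ$-algebra. Specialize at a general closed point, and extend scalars to an uncountable algebraically closed field $\Bbbk$ of odd characteristic $p$. The assumptions of Section~\ref{sec:vanishing} then hold, as do properties (a)--(c) of Theorem~\ref{thm:multisections}. The fiber $X_b$ is still an abelian variety, and intersection numbers do not change. We keep the same notation.

On $X_b$, the bundle $F^{e*}T_X$ is an extension of two trivial bundles, and $H^{-r}$ has cohomology only in degree $n$. So each $\shK_{e,r}$ is locally free near $b$. Let $\Pi \cong \PP^k$ be the intersection of $n-k$ very general hyperplanes through $b$, and let
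\[
Y = f^{-1}(\Pi).
\]
This is a complete intersection of dimension $n+k$ in $X$, smooth at $x$. At each step of the construction, $b$ is not an associated point of the restricted sheaves, so the next hyperplane avoids all of their countably many associated points. The equations of $\Pi$ therefore form a regular sequence on every $\shK_{e,r}$. Since $f$ is flat, it follows that
\begin{equation}\label{eq:Y}
H^i(Y, F^{e*}T_X \otimes H^{-r} \otimes L^m) \cong H^{i-n}\bigl( \Pi, \shK_{e,r}(m)|_\Pi \bigr).
\end{equation}
In particular, these groups vanish for $i < n$.

\subsection{The lower bound}

Let $M_i'$ be the irreducible component through $m_i$ of the preimage of $\Pi$ in $M_i$, and let $Z_i \subseteq Y$ be its image. Near $b$, both are finite \'etale over $\Pi$. Because a power of $A_i$ is the pullback of $\shO(1)$, the restriction of $A_i$ to $M_i'$ is ample at $m_i$.

The varieties $Z_1$ and $Z_2$ are smooth of dimension $k$ at $x$, with independent tangent spaces. So their union has embedding dimension $2k$ there. For $d \gg 0$, choose $n-k$ general sections of $H^d$ on $Y$ that vanish on $Z_1 \cup Z_2$. They cut out a complete intersection $W$ of dimension $2k$. It is smooth at $x$, and $Z_1$ and $Z_2$ are transversal in $W$ at that point. (When $k = n$, we simply have $W = Y = X$.)

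Use $\sigma$ to view $\zeta_2$ as a morphism to the pullback of $T_X^*$. Then Theorem~\ref{thm:growth} applies to $E = T_X|_W$. It gives a constant $\varepsilon > 0$ such that
\[
\dim H^k(W, F^{e*}T_X \otimes H^{-1}) \geq \varepsilon\, p^{2ke} \qquad \text{for } e \gg 0.
\]
Set $r = 1 + d(n-k)$. By the Koszul resolution of $\shO_W$ on $Y$, and the vanishing in \eqref{eq:Y} for $i < n$, the left-hand side is at most
\[
\dim H^n(Y, F^{e*}T_X \otimes H^{-r}) = \dim H^0(\Pi, \shK_{e,r}|_\Pi).
\]
Multiplication by a general linear form is injective, so this number does not decrease under a positive twist. By Proposition~\ref{prop:vanishing}, $\shK_{e,r}$ is $(m_0p^e)$-regular for large $e$, and the same is then true of its restriction to $\Pi$. Therefore
\begin{equation}\label{eq:lower}
\chi\bigl( \Pi, \shK_{e,r}(m_0 p^e)|_\Pi \bigr) \geq \varepsilon\, p^{2ke} \qquad \text{for } e \gg 0.
\end{equation}

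\subsection{The Riemann--Roch formula}

The odd Chern classes of $X$ vanish rationally, and $F^{e*}$ multiplies $\ch_j$ by $p^{je}$. By \eqref{eq:Y}, the left-hand side of \eqref{eq:lower} is equal to
\[
(-1)^n \int_X \Bigl( \sum_i p^{2ie} \ch_{2i}(T_X) \Bigr) \exp(-rH + m_0 p^e L)\, \bigl( 1 - \exp(-L) \bigr)^{n-k} \td(X).
\]
This is a linear combination of the numbers
\[
\int_X \ch_{2i}(T_X) \td_{2l}(X)\, H^\alpha L^\beta, \qquad 2i + 2l + \alpha + \beta = 2n, \quad \beta \geq n-k,
\]
with coefficients of size $O(p^{e(2i + \beta - n + k)})$. By \eqref{eq:Fujiki}, only the terms with $\alpha \geq \beta$ contribute. For these, $2i \leq 2n - 2\beta$, and hence
\[
2i + \beta - n + k \leq n + k - \beta \leq 2k.
\]
Equality holds throughout only when $\alpha = \beta = n-k$, $i = k$ and $l = 0$. Consequently,
\[
\chi\bigl( \Pi, \shK_{e,r}(m_0 p^e)|_\Pi \bigr) = \frac{r^{n-k}}{(n-k)!}\, \kappa\, p^{2ke} + O\bigl( p^{(2k-1)e} \bigr).
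\]
Comparing this with \eqref{eq:lower}, we get $\kappa > 0$. This proves Theorem~\ref{thm:A}. \qed

\end{document}
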